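\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dav}{D_{\mathrm{av}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hdim}{dim_H}
\DeclareMathOperator{\Pdim}{dim_P}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
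\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Hausdorff dimension for divergence in arithmetic quotients]
{Hausdorff dimension of the set of divergent trajectories of a
diagonalizable flow on an irreducible arithmetic quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G/\Gamma$ be a noncompact quotient of a semisimple Lie group by an irreducible arithmetic lattice, and let $(a_t)$ be any diagonalizable one-parameter subgroup. We compute, in a Riemannian metric, the Hausdorff and packing dimensions of the set of points whose trajectories diverge on average and, when the rational rank is at least two, of the set of points whose trajectories diverge. The common codimension is given by an explicit formula of Kaplan--Yorke type in the roots of $G$.
\end{abstract}
\maketitle

\section{Introduction}
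Let $\bG$ be a connected, almost $\Q$-simple algebraic $\Q$-group of positive $\Q$-rank. Let $\Gamma$ be an arithmetic lattice in $G=\bG(\R)^\circ$, and give $X=G/\Gamma$ a Riemannian metric. By Margulis' arithmeticity theorem this includes, up to finite covers, every quotient of a higher rank semisimple group by an irreducible nonuniform lattice. Let $H\ne0$ be an element of the Lie algebra $\fg$ such that $\ad H$ is diagonalizable over $\R$, and put $a_t=\exp(tH)$. We write $D$ for the set of $x\in X$ such that $a_tx\to\infty$ as $t\to\infty$. The larger set $\Dav$ consists of the points that \emph{diverge on average}: for each compact $E\subset X$, the set $\{t\ge0:a_tx\in E\}$ has density zero.

The dimensions of these sets will be expressed through roots, which are always counted with multiplicity. Let $\fa_0\subset\fa$ be the Lie algebras of a maximal $\Q$-split and a maximal $\R$-split torus, with compatible orders. Let $W$ be the Weyl group of $\fa$, $\rho$ half the sum of the positive roots, and $\Delta$ the set of simple $\Q$-roots. For $\alpha\in\Delta$ let $\omega_\alpha\in\fa^*$ be the sum of the roots in the unipotent radical of the maximal rational parabolic subgroup $P_\alpha$. After a conjugation, $H$ is a dominant element of $\fa$. Let $\Pi$ be the convex hull of $WH$ and set
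$$\sigma=\max\{\rho(Y):Y\in\Pi,\ \omega_\alpha(Y)=0\text{ for some }\alpha\in\Delta\},
\qquad\delta=\rho(H)-\sigma.$$
Let $\lambda_1\ge\dots\ge\lambda_m$ be the positive eigenvalues of $\ad H$ and $h=2\rho(H)$ their sum. Since $0\in\Pi$ and $\omega_\alpha(H)>0$, we have $0<\delta\le h/2$. Finally set
$$\kappa=k+\frac{\delta-\lambda_1-\dots-\lambda_k}{\lambda_{k+1}},
\quad\text{where}\quad\sum_{i\le k}\lambda_i\le\delta<\sum_{i\le k+1}\lambda_i.$$
Thus $\kappa$ is the dimension lost when an amount $\delta$ of entropy is removed from the fastest directions first.

\begin{theorem}\label{thm:main}
We have $\Hdim\Dav=\Pdim\Dav=\dim G-\kappa$. If $\rank_\Q\bG\ge2$, then also
$$\Hdim D=\Pdim D=\dim G-\kappa.$$
On every unstable leaf the codimension is the same.
\end{theorem}

Here $\Hdim$ and $\Pdim$ are Hausdorff and packing dimension. For $\SL(d,\R)/\SL(d,\Z)$, the number $\delta$ is the sum of the positive eigenvalues of the matrix $H$. For a Hilbert modular group, with arbitrary speeds in the factors, $\delta=h/2$. For $\Sp(2n,\Z)$ and $H=\frac12\diag(I_n,-I_n)$ one finds $\kappa=n/2$. By Dani's correspondence, the symmetric $n\times n$ matrices that are singular in the sense of Khintchine therefore form a set of dimension $n^2/2$ when $n\ge2$.

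Following Dani \cite{Da}, the trajectory of $g\Gamma$ is \emph{degenerate} if $a_tgv\to0$ for a nonzero rational vector $v$ in some $\Q$-representation of $\bG$. In $\Q$-rank one every divergent trajectory is degenerate, and in higher $\Q$-rank there are others \cite{Da,We}. Cheung \cite{Ch1} proved that $D$ has codimension $\frac12$ for the diagonal flow on $(\SL(2,\R)/\SL(2,\Z))^n$, $n\ge2$, and offered this as evidence that the degenerate trajectories are only a small part of $D$. This is true for all the flows considered here.

\begin{corollary}\label{cor:deg}
If $\rank_\Q\bG\ge2$, the points on degenerate divergent trajectories form a set of dimension strictly less than $\Hdim D$.
\end{corollary}

After \cite{Ch1}, the dimension of $D$ was found for flows on $\SL(d,\R)/\SL(d,\Z)$ with two distinct eigenvalues, in the work of Cheung \cite{Ch2}, Cheung--Chevallier \cite{CC}, Kadyrov--Kleinbock--Lindenstrauss--Margulis \cite{KKLM} and Das--Fishman--Simmons--Urba\'nski \cite{DFSU}. In that case all the $\lambda_i$ are equal. Products of such flows are treated in \cite{AGMS}, and bounds for $\Dav$ in real rank one are given in \cite{KP}. The related problem of weighted singular vectors was solved in \cite{LSST,KiP,YZ}. For a general diagonal flow on $\SL(d,\R)/\SL(d,\Z)$, Solan \cite{So} computed the dimension of $D$ in a metric adapted to the flow. This gives only bounds in the Riemannian metric, where the problem was left open. For general $G/\Gamma$, Guan--Shi \cite{GS} proved Cheung's conjecture that the codimension is positive. Theorem~\ref{thm:main} gives its value for all irreducible arithmetic lattices. We do not treat reducible or nonarithmetic lattices.

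The main difficulty is the lower bound when the $\lambda_i$ differ. A single excursion into a cusp may lose its entropy in slow directions, which is expensive in dimension. We show that over many excursions the loss always migrates to the fastest directions (Theorem~\ref{thm:proj}). Dichotomies of this kind are known for self-affine measures and surface repellers; see \cite{HR,LPTX,LPZ}. Here the flow has a noncompact centralizer that must be controlled, so our measure comes from a Markov chain with a continuous state space. The proof borrows Hochman's use of exponential separation \cite{Ho}, and the idea of extracting invariance from the drift of two nearby orbits, as in \cite{Li,BQ}. The excursions are modelled on the templates of \cite{DFSU,So}. Between two excursions the orbit is kept away from compact sets by a second cusp, which is the mechanism of \cite{Ch1}, placed inside a Levi subgroup. The upper bound follows the height function method of \cite{KKLM}, with an auxiliary linear form as in Mor's work \cite{Mo} on $\SL(d,\R)$.

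\textit{Outline.}
In \S\ref{S:Endpt} we reduce the problem to one unstable leaf. In \S\ref{S:Chain} we construct excursions and join them by a Markov chain. The lower bound is proved in \S\ref{S:Lower}. A height function is built in \S\ref{S:Height} and is used in \S\ref{S:Upper} to prove the upper bound and Corollary~\ref{cor:deg}.

\section{Endpoints and paths}\label{S:Endpt}
Finite covers change neither divergence nor dimension. So we assume that $\bG$ is simply connected, whence $G=\bG(\R)$, and that $\Gamma$ is torsion free. Fix a maximal compact subgroup $K$ whose Lie algebra is orthogonal to $\fa$. We use a right invariant metric $d$ on $G$ for which the eigenspaces $\fg_\lambda$ of $\ad H$ are orthogonal, and put $|g|=d(g,e)$. Representations carry $K$-invariant Euclidean norms with orthogonal weight spaces. The letters $c,C$ denote positive constants whose values may change.

\textbf{Unstable coordinates.}
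Let $U$ and $U^-$ be the expanding and contracting horospherical subgroups of $(a_t)$, let $Z$ be the centralizer of $H$, and put $Q^+=ZU$, $Q^-=ZU^-$. Whether $g\Gamma$ lies in $D$, or in $\Dav$, depends only on the endpoint $Q^-g$, and is unchanged by right multiplication by the dense subgroup $\bG(\Q)$. Each of the two sets of endpoints therefore has the same dimension in every open subset of $Q^-\backslash G$. The maps $u\mapsto Q^-ux$ are charts of this space. Hence it suffices to prove, for one $x$, that $\{u\in U:ux\in D\}$ has dimension $m-\kappa$, and likewise for $\Dav$. With $\lambda_*=\lambda_{k+1}$, a direct computation gives
\begin{equation}\label{eq:KY}
m-\kappa=\frac{h-\delta+\sum_i(\lambda_*-\lambda_i)^+}{\lambda_*}
=\int_0^\infty\min\Big(h-\delta,\sum_{\lambda_i\le1/t}\lambda_i\Big)\,dt .
\end{equation}

If $u\in U$ and $ug\in Q^-U$, define $u\cdot g\in U$ by $ug\in Q^-(u\cdot g)$. The set $Q^-U$ is the nonvanishing locus of a matrix coefficient that equals $1$ on $U$. A power $J$ of this coefficient and an integer $d_0$ have the following property: for all $g\in G$ and $b\in U$,
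\begin{equation}\label{eq:poly}
J(ug)\log\big((u\cdot g)bu^{-1}\big)\text{ is polynomial of degree}\le d_0\text{ in }\log u.
\end{equation}

\textbf{Paths.}
A \emph{path} of duration $T$ from $x\in G$ to $y\in G$ is an identity $y=a_Tux\gamma$ with $u\in U$ and $\gamma\in\Gamma$. We call $\gamma$ its \emph{word} and $(a_tux\Gamma)_{0\le t\le T}$ its \emph{track}. All our paths will have $|u|\le1$. Consecutive paths can be concatenated, and their words multiply.

\begin{lemma}\label{lem:perturb}
Let $y=a_Tux\gamma$ be a path, let $x'$ be close to $x$, and put $u'=u\cdot(xx'^{-1})$. Then $y'=a_Tu'x'\gamma$ lies in $Q^-y$, and $d(a_tux,a_tu'x')\le Cd(x,x')$ for all $t\ge0$. If $x'=znx$ with $z\in Z$ and $n\in U^-$, then $y'=z'n'y$ with $|z'|\le|z|+C|n|$ and $|n'|\le Ce^{-\lambda_mT}|n|$.
\end{lemma}
\begin{proof}
We have $u'x'=qux$, where $q\in Q^-$ is a smooth function of $u$ and $x'x^{-1}$ which equals $z$ when $x'=zx$. Conjugation by $a_t$ fixes $Z$ and contracts $U^-$.
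\end{proof}
We call the new path the \emph{perturbation} of the old one that starts at $x'$.

\section{Encoding via a Markov chain}\label{S:Chain}
In this section we construct a random trajectory that stays in the cusps and has entropy close to $h-\delta$.

Fix $\alpha\in\Delta$ at which $\sigma$ is attained. Write $P=P_\alpha=LN$, let $P'=LN'$ be the opposite parabolic subgroup, and put $\omega=\omega_\alpha$. If $v$ is a rational vector spanning the top exterior power of $\fn$, then $pv=\pm e^{\omega(p)}v$ extends $\omega$ to a homomorphism $P\to\R$. Let $L^1=L\cap\ker\omega$ and $\Gamma_L=\Gamma\cap L$.

Let $L_j$ be the groups of real points of the $\Q$-isotropic $\Q$-simple factors of the adjoint group of $L$. There is at least one if $\rank_\Q\bG\ge2$, and none otherwise. Let $X_j$ be the quotient of $L_j$ by the image of $\Gamma_L$, and let $p_j\in X_j$ denote the image of $p\in P$. The maps $L/\Gamma_L\to X$ and $L^1/\Gamma_L\to\prod X_j$ are proper. We say that $Y\in\fa$ \emph{moves} $X_j$ if its projection to the Lie algebra of $L_j$ is nonzero.

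\begin{lemma}\label{lem:weyl}
For each $\eps>0$ there are $Y_0,\dots,Y_q\in WH$ and positive numbers $\theta_0,\dots,\theta_q$ with sum $1$ such that
\begin{enumerate}
\item[(a)] $Y_0$ is antidominant, $Y_{q-1}=Y_q=H$, and for $0<i<q$ we have $Y_i=s_{\beta_i}Y_{i-1}$ for a positive root $\beta_i$ with $\beta_i(Y_{i-1})<0$;
\item[(b)] every $X_j$ is moved by some $Y_i$;
\item[(c)] $\sum\theta_i\omega(Y_i)=0$ and $\sum_{i<q}\theta_i\big(\rho(H)+\rho(Y_i)\big)>h-\delta-\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maximum of $\rho$ on $\Pi\cap\ker\omega$ is attained on an edge of $\Pi$. The ends of an edge differ by a reflection, so they are comparable in the Bruhat order on $WH$. Extend them to a maximal chain $Y_0,\dots,Y_{q-1}$ and put $Y_q=H$. This gives (a). The maximizing point provides nonnegative weights that satisfy (c), since $\rho(H)+\sigma=h-\delta$. As $\omega(Y_0)<0<\omega(H)$, they can be perturbed to positive weights.

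For (b), choose a simple root $\beta$ of $\fa$ in $L_j$ that belongs to a real simple factor of $\fg$ on which $H\neq0$. Write $Y_i=w_iY_0$ with $w_i$ of minimal length. For $0<i<q$, a reduced word for $w_{i-1}$ is obtained from any reduced word for $w_i$ by deleting one letter \cite[\S2.5]{BB}. The letter $s_\beta$ occurs in $w_{q-1}$, because $H-Y_0$ has a nonzero coefficient on $\beta^\vee$. Take the first $i$ such that $w_i$ contains a letter $s_{\beta'}$ with $\langle\beta,\beta'\rangle\ne0$. This is the deleted letter, and all other letters of $w_i$ fix $\beta$. Hence $\langle\beta,\beta_i\rangle\ne0$, so $\beta(Y_{i-1})\ne\beta(Y_i)$, and one of these two vectors moves $X_j$.
\end{proof}

\textbf{Excursions.}
A \emph{target} is a choice, for each $j$, of a relatively compact open set $\cO_j\subset X_j$ that meets every component. Given a target, choose a compact set $C_\cO\subset L^1$ whose image in $L^1/\Gamma_L$ is the preimage of $\prod\overline{\cO_j}$. For $Y\in WH$ let $K_Y=\{k\in K:\Ad(k)Y=H\}$, so that
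$$a_tkp=k\exp(tY)p\qquad(k\in K_Y,\ p\in P).$$
Put $\Omega=K_{Y_0}C_\cO$ and $\Omega'=K_HC_\cO$. Fix a small $r_0>0$, depending only on $G$ and $H$. Fix also a basis of a lattice $\Lambda\subset\fn$ with $\exp\Lambda\subset\Gamma$, and let $\Lambda_R$ be the set of vectors of $\Lambda$ with coordinates in $[-R,R]$.

\begin{lemma}\label{lem:exc}
Let $\Omega$ and $\Omega'$ come from two targets, not necessarily the same, and let $\eps,\eta,R>0$. For all large $T$ and every $x$ within $r_0$ of $\Omega$, there are at least $e^{(h-\delta-\eps)T}$ elements $\gamma\in\Gamma\cap P$ with the following property. There are a factorization $\gamma=\gamma_a\gamma_b$ in $\Gamma\cap P$ and a point $y\in\Omega'$ such that, for every $\nu\in\Lambda_R$, some path of duration $T$ with word $\gamma_a\exp(\nu)\gamma_b$ leads from $x$ to a point within $\eta$ of $y$. Along these paths
\begin{equation}\label{eq:deep}
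\|a_tuxv\|\le Ce^{-c\min(t,T-t)},
\end{equation}
where $c$ and $C$ depend on $\eps$ but not on the targets.
\end{lemma}
\begin{proof}
We first build a pseudo-orbit in phases $0,\dots,q$. During phase $i$ its points have the form $kp$ with $k\in K_{Y_i}$ and $p\in P$.

\emph{Start.} A small element of $U^-U$ takes $x$ to a point $zk\ell$ with $z\in Z$ small and $k\ell\in\Omega$. By the Iwasawa decomposition of the centralizer of $Y_0$, this point is $k_0p_0$, where $k_0\in K_{Y_0}$, $p_0$ lies in a compact subset of $P$, and $\omega(p_0)=O(1)$. Choose durations $t_i=\theta_iT+O(1)$ with sum $T$ such that $\omega(p_0)+\sum t_i\omega(Y_i)=0$.

\emph{Turns.} At the start of phase $i$, $0<i<q$, we use the $\SL_2$ identity $u=nsn$. Here $u$ and $n$ lie in the root groups of $-\beta_i$ and $\beta_i$, and $s\in K$ represents $s_{\beta_i}$. Replace $kp$ by
$$(ks)(np)=(kn^{-1}k^{-1})(kuk^{-1})\,kp.$$
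By (a) this is a jump by a bounded element of $U^-U$, and $ks\in K_{Y_i}$. It changes $p_j$ only if $Y_i$ moves $X_j$.

\emph{Branching.} Let $U_i$ be the expanding horospherical subgroup of $\exp(tY_i)$, and fix $\eta'$ much smaller than $\eta$. In phase $i<q$ we next replace $p$ by $up$, where $u\in U_i\cap P$ and $|u|\le\eta'$, and flow for time $t_i$. We require $(\exp(t_iY_i)up)_j\in\cO_j$ whenever $Y_i$ moves $X_j$. By Moore's theorem the flow is mixing on each component of the product of these $X_j$. So expanding horospheres equidistribute, uniformly over compact sets of base points \cite[\S2]{KM}, and a proportion at least $c$ of the $u$ qualify. Among them choose a set whose conjugates by $\exp(t_iY_i)$ are separated by a large constant. Since $P$ contains all positive root groups, the number of choices can be taken to be at least
$$c\exp\Big(t_i\sum_{\beta>0}\beta(Y_i)^+\Big)=c\exp\big(t_i(\rho(H)+\rho(Y_i))\big).$$

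\emph{Last phase.} By (b), at the start of phase $q$ we have $p_j\in\cO_j$ for all $j$. Also $\omega(p)\le-cT$. So for some $\gamma_a\in\Gamma\cap P$ we have $p\gamma_a=\ell n$, where $n\in N$ is bounded and $\ell\in L$ contracts $\fn$ by a factor $O(e^{-cT})$. For each $\nu\in\Lambda_R$ the point $kp\gamma_a\exp\nu$ is then exponentially close to $k\ell$, and we jump to $k\ell$. We make one qualifying perturbation as above, now in $U_q\cap L$, and flow for time $t_q$. We arrive at $k\ell'$ with $k\in K_H$, $\ell'\in L^1$ and $\ell'_j\in\cO_j$ for all $j$. Thus $y=k\ell'\gamma_b\in\Omega'$ for some $\gamma_b\in\Gamma_L$.

\emph{Shadowing.} There are boundedly many jumps. Each is within $O(\eta')$ of a bounded element of $U^-U$ and is followed by a long flow. Suppose that before a jump the pseudo-orbit is at $g\,a_tux$, up to the right factor from $\Gamma$, with $u\in U$, $g\in Q^-$ and $|g|=O(\eta')$. The jump times $g$ equals $n^-g'u'$, with $n^-\in U^-$ and $u'\in U$ bounded, $g'\in Q^-$ and $|g'|=O(\eta')$. We absorb $u'$ into $u$, and the flow contracts $n^-$. By induction we obtain a path that stays a bounded distance from the pseudo-orbit and ends within $\eta$ of $y$.

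If two of these paths have the same word, they are a bounded distance apart in $G$ at time $T$, and hence at all earlier times. Because of the separation, they come from the same choices. So (c) gives the required number of words. Finally, along the pseudo-orbit $\omega(p)$ is a convex function of time, by (a). It is $O(1)$ at both ends and at most $-cT$ at time $t_0$. This gives (\ref{eq:deep}).
\end{proof}

Reverse the order of the roots. This replaces $P$ by $P'$ and $\rho$ by $-\rho$. It does not change the maximum on $\Pi\cap\ker\omega$, because the longest Weyl element of $L$ preserves this set and negates $\rho$ on it. So the lemma also gives excursions from $\Omega'$ to $\Omega$, with words in $\Gamma\cap P'$.

By (\ref{eq:deep}), the track of an excursion can meet a given compact set $E\subset X$ only within a bounded time of its two ends, and the bound does not depend on the targets. If $\rank_\Q\bG\ge2$ and $\cO_1$ lies far enough out in $X_1$ for both targets, then $\Omega\Gamma$ and $\Omega'\Gamma$ are so far from $E$ that the track misses $E$ altogether.

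\textbf{The chain.}
We shall consider Markov chains on a compact set $\cX\subset G$ whose steps are paths $x_n=au_nx_{n-1}\gamma_n$ of a fixed duration $\tau$, where $a=a_\tau$. The first $n$ steps concatenate to a path
$$x_n=a^n\xi_nx_0w_n,\qquad\xi_n=(a^{1-n}u_na^{n-1})\,\xi_{n-1},\qquad w_n=\gamma_1\cdots\gamma_n,$$
where $\xi_0=e$. Put $\xi=\lim\xi_n\in U$.

For each of the finitely many proper parabolic subgroups $Q\supset Q^+$ of $G$, let $v_Q\in\bigwedge^{\dim Q}\fg$ represent its Lie algebra. Let $v_Q(x)$ be the unit vector in the direction of $x^{-1}v_Q$. For a quadratic form $F$ on this space, $\|F\|$ is the maximum of $|F|$ on the unit vectors of the cone $\R Gv_Q$. On polynomials of degree at most $d_0$ on $U$ we fix any norm.

\begin{theorem}\label{thm:chain}
Given $\eps>0$ and a compact set $E\subset X$, there is such a chain, with a bounded number of options at each step and finitely many words in all, with the following properties. The constants do not depend on the initial state $x$.
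\begin{enumerate}
\item[(M1)] Each track spends time at most $\eps\tau$ in $E$, and misses $E$ if $\rank_\Q\bG\ge2$.
\item[(M2)] The chains started at $x$ and $x'$ can be coupled step by step so that, with probability at least $1-Cn\,d(x,x')$, we have $\gamma_k'=\gamma_k$, $x'_k\in Q^-x_k$ and $d(x_k,x_k')\le Cd(x,x')$ for $1\le k\le n$. In that event $\xi'_n=\xi_n\cdot(xx'^{-1})$.
\item[(M3)] $\PP_x(w_n=w)\le e^{-(h-\delta-\eps)\tau n}$ for all $w\in\Gamma$.
\item[(M4)] $\PP_x(|F(\xi)|\ge c\|F\|)\ge\frac12$ for each polynomial $F$ of degree at most $d_0$.
\item[(M5)] $\PP_x(|F(v_Q(x_n))|<C^{-n}\|F\|)\le2^{-n}$ for each $Q$ and each quadratic form $F$.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Lemma~\ref{lem:exc} with $\eps/2$. Choose one target, far enough out for a neighbourhood of $E$, and let $\cX$ be the closed $r_0$-neighbourhood of $\Omega$. Cover $\cX$ by balls with centres $c_1,\dots,c_M\in\cX$ and radius much smaller than $r_0$. Let $(\phi_i)$ be a subordinate Lipschitz partition of unity, and put $\theta=1/(2M)$.

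\emph{Words in general position.} Consider the following finite list of vectors in representations of $G$: the vectors $v_Q\otimes v_Q$, and a high tensor power $v^-$ of the vector representing the Lie algebra of $Q^-$. The power is chosen so that every polynomial of degree at most $d_0$ on $U$ is a linear function of $u^{-1}v^-$.

The groups $N$ and $N'$ generate a normal $\Q$-subgroup, so $(NN')^l$ is Zariski dense in $\bG$ for some $l$. Starting from any point of $\cX$, choose $2l$ excursions of a duration $T_1$, alternately for $P$ and $P'$, each starting at the point $y$ of the one before. Choose their parameters $\nu$ independently and uniformly. If $\eta$ is small, Lemma~\ref{lem:perturb} joins them into a random path that ends within $r_0/2$ of $\Omega$. Call it a \emph{tail}, and let $\gamma''$ be its word.

As a function of the parameters, $\gamma''$ is a polynomial map of bounded degree. It has Zariski dense image, because $L$ normalizes $N$ and $N'$. Let $w$ be a unit vector in the cone over the orbit of a vector on our list, and let $F$ be a linear form that does not vanish identically on this cone. By the Schwartz--Zippel lemma, $F(\gamma''^{\pm1}w)=0$ with probability at most $C/R$. Fix $R$ with $C/R\le\theta$, and then fix $T_1$. Only finitely many laws of $\gamma''$ can now occur. So by compactness there is $c_1>0$ with
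\begin{equation}\label{eq:margin}
\PP\big(|F(\gamma''^{\pm1}w')|<c_1\|F\|\text{ for some $w'$ within $c_1$ of }w\big)\le\theta
\end{equation}
for either sign and all tails, all $w$ and all $F$. Again $\|F\|$ is the maximum on the unit vectors of the cone.

\emph{Definition of the chain.} Let $T$ be very large. From $c_i$ make one excursion for $P$ and then one for $P'$, each of duration $T$, with $\nu=0$ and with uniformly chosen words. Let $\gamma'$ be the product of these two words. Then add a tail. This defines a law $\mu_i$ on paths of duration $\tau=2T+2lT_1$ from $c_i$, with word $\gamma=\gamma'\gamma''$. At the state $x$, choose $i$ with probability $\phi_i(x)$, choose a path according to $\mu_i$, and follow its perturbation that starts at $x$. The new state lies in $\cX$, and (M1) holds for large $T$.

\emph{Proof of} (M2). Use the same index and the same path for both chains whenever possible. At each step this fails with probability $O(d(x_k,x_k'))$. After the first step the states differ by an element of $Q^-$. By Lemma~\ref{lem:perturb} its $U^-$-part decays geometrically, so its $Z$-part stays $O(d(x,x'))$.

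\emph{Proof of} (M3). Two histories with the same $w_n$ give orbits in $G$ that are a bounded distance apart at time $n\tau$, and hence at all earlier times. So, given $w$, the product of the words up to the end of any long excursion has at most $C$ possible values, with $C$ independent of $T$. Therefore $\PP_x(w_n=w)\le(Ce^{-(h-\delta-\eps/2)T})^{2n}$, which suffices for large $T$.

\emph{Proof of} (M4). Let $\xi^{(1)}$ be the limit point of the chain started at $x_1$. The vector $(\xi x)^{-1}v^-$ is proportional to $\gamma_1'\gamma_1''(\xi^{(1)}x_1)^{-1}v^-$. The direction of $(\xi^{(1)}x_1)^{-1}v^-$ is determined up to $O(e^{-\lambda_mT})$ by the index and path chosen at the second step. Fix these, and the first step up to its tail, and apply (\ref{eq:margin}). Summing over the $M$ values of the second index, we get $|F(\xi)|\ge c\|F\|$ outside an event of probability $M\theta=\frac12$.

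\emph{Proof of} (M5). Since $Q\supset Q^+$, we have $v_Q(x_k)=\pm v_Q(x_{k-1}\gamma_k)$. For $x$ in the $i$th ball, the line through $v_Q(x\gamma')$ is determined up to $O(e^{-\lambda_mT})$ by $i$ and the two long excursions. So by (\ref{eq:margin}), for every $F$ there is a set of \emph{$F$-exceptional} paths, of $\mu_i$-measure at most $\theta$, outside which $|F(v_Q(x\gamma))|\ge c\|F\|$ for all $x$ in the ball.

Put $F_k=F\circ(\gamma_{k+1}\cdots\gamma_n)^{-1}$. If the event in (M5) occurs with $C$ large, then the $k$th path is $F_k$-exceptional for every $k\le n$. The probability of a sequence of indices $i_k$ and paths is at most the product of the $\mu_{i_k}$-measures of the paths. Fix the indices and sum over the paths, first to last, noting that $F_k$ depends only on later paths. The sum is at most $\theta^n$, and $M^n\theta^n=2^{-n}$.
\end{proof}

\section{Lower bound calculation}\label{S:Lower}
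In this section we show that the projections of $\xi$ along the fast directions have as much entropy as possible, and we deduce the lower bound.

\textbf{Entropy of projections.}
Fix a chain as in Theorem~\ref{thm:chain}. Rescale time so that $\tau=1$, and let $h_0$ be the resulting exponent in (M3). Let $\cG_k$ denote the initial state together with the first $k$ steps. We write $\sH$ for entropy and $\sI$ for mutual information.

Let $V$ be a connected normal subgroup of $U$ normalized by $a$, and let $\pi:U\to\bar U=U/V$ be the projection. Let $h_V$ be the trace of $\ad H$ on the Lie algebra of $\bar U$. On $\bar U$ put $d_t(y',y)=|a^ty'y^{-1}a^{-t}|$. Let $\cP_t$ be a partition of $\bar U$ into sets of $d_t$-diameter at most $1$, each containing a $d_t$-ball of radius $1/5$.

\begin{theorem}\label{thm:proj}
For each $\eps'>0$ and all large $n$, we have for every $x\in\cX$
$$\sH_x(\cP_n(\pi\xi_n))\ge(\min(h_0,h_V)-\eps')\,n.$$
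\end{theorem}

It is convenient to observe $\pi\xi$ through noise. Let $\chi_t$, $t\in\Z$, be independent elements of $\bar U$ with a common smooth, compactly supported density, and put
$$\Xi_t=(a^{-t}\chi_ta^t)(a^{-t-1}\chi_{t+1}a^{t+1})\cdots\ \pi\xi .$$
Then $\Xi_t$ is obtained from $\Xi_{t+1}$ by adding independent noise. The total noise in $\Xi_t$ has, at scale $d_t$, a fixed smooth and compactly supported density. Hence
$$E_t(x):=\sI_x(\cG_\infty;\Xi_t)=\sH_x(\cP_t(\pi\xi))+O(1),$$
and $E_t$ is continuous by (M2). The chain rule and the Markov property give
\begin{equation}\label{eq:chainrule}
E_t(x)=\iota_t(x)+\EE_xE_{t-1}(x_1),\qquad\iota_t(x):=\sI_x(\cG_1;\Xi_t).
\end{equation}
The functions $\iota_t$ are continuous, uniformly bounded, and nondecreasing in $t$.

Now let $x_0$ have an ergodic stationary law, and put $E(t)=\EE E_t(x_0)$. By (\ref{eq:chainrule}), $E(t)-E(t-1)$ increases to a limit $e_V\le h_V$. Also $\sI(\cG_k;\Xi_t|x_0)=E(t)-E(t-k)$. Therefore, for fixed $R\ge0$,
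\begin{equation}\label{eq:forget}
\sI(\cG_k;\Xi_{t+R}\,|\,\Xi_t,x_0)\to0\quad\text{as }t-k\to\infty.
\end{equation}

\begin{lemma}\label{lem:drift}
Suppose $V\ne U$ and $e_V<h_0$. Then $\bar U$ has a central one-parameter subgroup $S$, on which $\ad H$ acts by a scalar $\lambda$, such that $e_V\ge e_{V'}+\lambda$ for $V'=\pi^{-1}S$.
\end{lemma}
\begin{proof}
Since $e_V<h_0$, many different histories have nearly the same projection. We give two of them the same future and wait until their projections separate. By (\ref{eq:forget}) the separation cannot be detected, and this forces invariance.

\emph{Step 1: the displacement of two histories.} Partition $\cX$ into $n^{O(1)}$ cells of diameter at most $n^{-2}$, and mark a point $x_*$ in each. Fix $\zeta_1,\dots,\zeta_l\in U$ such that no nonzero polynomial of degree at most $d_0$ vanishes at all of them. For $t\ge n$, let $\Theta_t$ record the cell of $x_n$ and the $\cP_t$-cells of the points
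$$\pi(a^{-n}\zeta_j'a^n\xi_n),\qquad\text{where }\zeta_j'=\zeta_j\cdot(x_*x_n^{-1}).$$
It is a function of $\cG_n$. For two histories of length $n$ with the same $x_0$, ending in the same cell, put
$$g=x_nx_n'^{-1},\qquad b=a^n\xi_n'\xi_n^{-1}a^{-n},$$
$$\Phi(u)=\pi\big((u\cdot g)bu^{-1}\big),\qquad\Phi_t(u)=a^{t-n}\Phi(u)a^{n-t}.$$
The $d_t$-distance between their $j$th recorded points is $|\Phi_t(\zeta_j')|$. Let $B\subset U$ be a large ball in exponential coordinates. As $g\to e$ and $\zeta'_j\to\zeta_j$, (\ref{eq:poly}) shows that
\begin{equation}\label{eq:C1}
\text{if $\Theta_t=\Theta_t'$, then $\log\Phi_t$ is bounded in $C^1(B)$,}
\end{equation}
uniformly in $n$ and $t$.

\emph{Step 2: exponential separation.} We claim that there is $C_1$ such that, for $x_0$ in a set of measure $1-o(1)$, the variable $\Theta_t$ determines $w_n$ whenever $t\ge C_1n$.

Let $\varphi:U\to\R$ be a nontrivial character that vanishes on $V$. It is a nonconstant rational function on the complexification of the projective variety $Q^-\backslash G$. Its polar divisor is nonempty and is a union of components of the complement of the open cell. The stabilizer $Q$ of this divisor is therefore a proper parabolic subgroup containing $Q^+$. If $\pi(u\cdot g_1)=\pi(u)$ for all $u\in B$, then $g_1$ preserves $\varphi$ and so lies in $Q$. The \L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR} now gives
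\begin{equation}\label{eq:loj}
\|v_Q\wedge g_1v_Q\|\le C\sup_{u\in B}\big\|\log\pi\big((u\cdot g_1)u^{-1}\big)\big\|^c
\end{equation}
for $g_1$ near any given compact subset of $U$.

Let $\gamma=w_nw_n'^{-1}\ne e$. Since $\bG$ is almost $\Q$-simple and $\Gamma$ is torsion free, $\gamma$ is noncentral in every real simple factor, so it acts nontrivially on $G/Q$. Hence some coordinate $F_\gamma$ of $w\mapsto w\wedge\gamma w$, in a rational basis, does not vanish identically on the cone $\R Gv_Q$. This can be tested on a fixed finite set of algebraic points of the cone. The coefficients of $F_\gamma$ are rational, of size at most $C^n$, with bounded denominators. So Liouville's inequality gives $\|F_\gamma\|\ge C^{-n}$. There are at most $C^n$ such $\gamma$. Apply (M5) to the stationary chain, started a large multiple of $n$ steps before time $0$. We find that with probability $1-o(1)$,
\begin{equation}\label{eq:dioph}
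\|v_Q\wedge x_0\gamma x_0^{-1}v_Q\|\ge C^{-n}\quad\text{for all these }\gamma.
\end{equation}

Suppose now that $\Theta_t=\Theta_t'$. By (\ref{eq:C1}), $\log\Phi=O(e^{-\lambda_m(t-n)})$ on $B$. In particular $b=b_1b_2$, with $b_1$ bounded and $b_2\in V$ of matrix norm at most $C^n$. Apply (\ref{eq:loj}) to
$$g_1=gb_1=(a^n\xi_n)\,x_0w_nw_n'^{-1}x_0^{-1}\,(a^n\xi_n)^{-1}b_2^{-1}.$$
The outer factors lie in $Q$ and have norm at most $C^n$. So the left side of (\ref{eq:dioph}) is at most $C^ne^{-c(t-n)}$. If $t\ge C_1n$ with $C_1$ large, this forces $w_n=w_n'$, as claimed.

\emph{Step 3: choice of a scale.} The points recorded by $\Theta_n$ are a bounded $d_n$-distance from $\pi\xi$, so $\sH(\Theta_n|x_0)\le e_Vn+o(n)$. By Step~2 and (M3), $\sH(\Theta_t|x_0)\ge h_0n-o(n)$ for $t\ge C_1n$. For an integer $r\ge1$ we always have $\sH(\Theta_{t+r}|\Theta_t,x_0)\le Cr$. So there is $c_2>0$, independent of $r$, such that for every large $n$ some $t=t(n)\in[n+\sqrt n,C_1n]$ satisfies
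$$\sH(\Theta_{t+r}|\Theta_t,x_0)\ge c_2r.$$

Take two histories of length $n$ that share $(x_0,\Theta_t)$ and are conditionally independent given it. Each has the stationary law. Let $p$ be the probability that $|\Phi_{t+r}(\zeta_j')|>1$ for some $j$. When this event fails, $\Theta_{t+r}$ determines $\Theta'_{t+r}$ up to a number of choices that is bounded independently of $r$. Hence $c_2r\le C+Cpr$. Fixing $r$ large, we get $p\ge c$. So $\log\Phi_t$ is always bounded in $C^1(B)$, and with probability at least $c$ its supremum on $B$ is at least $c$.

\emph{Step 4: the displacement is nearly central.} Let $A\in\fg_\lambda$ with $\lambda>0$, and let $\partial_A$ be the derivative along $\exp(sA)u$. The group $Q^-$ preserves $\bigoplus_{\lambda'\le\lambda}\fg_{\lambda'}$. So the right logarithmic derivative of $u\mapsto(u\cdot g)b$ along $\partial_A$ has no component of eigenvalue greater than $\lambda$. Project to $\bar U$, where this map becomes $\Phi(u)\pi(u)$, and conjugate by $a^{t-n}$. It follows that
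$$(\partial_A\Phi_t)\Phi_t^{-1}+e^{\lambda(t-n)}\Ad(\Phi_t)\bar A$$
has no component of eigenvalue greater than $\lambda$, where $\bar A=d\pi(A)$. But $\Ad(\Phi_t)\bar A-\bar A$ has only such components. By (\ref{eq:C1}) it is $O(e^{-\lambda(t-n)})$. Thus $\Phi_t(u)$ is within $o(1)$ of the centre of $\bar U$, uniformly on $B$.

\emph{Step 5: almost invariance.} Continue the two histories with the coupling (M2). With probability $1-O(1/n)$ it succeeds up to time $n'=\lceil2C_1n\rceil$. Then
$$\pi\xi'_{n'}=a^{-t}\Phi_t(u)a^t\,\pi\xi_{n'},\qquad u=a^n\xi_{n'}\xi_n^{-1}a^{-n}.$$
Put $k=n+\lfloor\sqrt n/2\rfloor$. The histories up to time $k$ determine $u$ to within $o(1)$. So they determine a bounded central element $s_n$ within $o(1)$ of $\Phi_t(u)$. By Step~3, (\ref{eq:poly}) and (M4) applied at $x_n$, we have $|s_n|\ge c$ with probability at least $c$.

Let $\cL_j$ and $\cL'_j$ be the conditional laws of $\Xi_{t+j}$ given the first and the second history up to time $k$. The noise is smooth and $s_n$ is central. So for each fixed $j\in\Z$, in total variation,
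\begin{equation}\label{eq:translate}
\EE\|\cL'_j-(a^{-t}s_na^t)\cL_j\|\to0\quad\text{as }n\to\infty.
\end{equation}
At scale $d_{t-R}$ this translation has size $O(e^{-\lambda_mR})$, and so
$$\EE\|\cL'_{-R}-\cL_{-R}\|\le Ce^{-\lambda_mR}+o(1).$$
For $j\ge-R$, let $\mathcal K$ be the kernel that gives the law of $\Xi_{t+j}$ conditioned only on $\Xi_{t-R}$ and $x_0$. By (\ref{eq:forget}) and Pinsker's inequality, $\EE\|\cL_j-\cL_{-R}\mathcal K\|\to0$. The same holds for the second history, with the same kernel. Hence $\EE\|\cL'_j-\cL_j\|\le Ce^{-\lambda_mR}+o(1)$ for every large $R$.

For central $s$, let $\Psi_i(x,s,j)$ be the total variation distance between the laws of $\Xi_{i+j}$ and $a^{-i}sa^i\,\Xi_{i+j}$ under $\PP_x$. With (\ref{eq:translate}), we have proved that for every $j$,
\begin{equation}\label{eq:almost}
\EE\,\Psi_{t-k}(x_k,s_n,j)\to0.
\end{equation}

\emph{Step 6: invariance.} Extend the stationary chain to negative times. By convexity, $\Psi_{i+1}(x,s,j)\le\EE_x\Psi_i(x_1,s,j)$. So $\Psi_i(x_{-i},s,j)$ is a bounded reverse submartingale, and it converges almost surely to a limit $\Psi(s,j)$. These functions are nondecreasing in $j$, subadditive in $s$, and Lipschitz in $s$ with a constant depending only on $j$. Hence the convergence is locally uniform in $s$, and
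$$\mathcal S=\{s:\Psi(s,j)=0\text{ for all }j\}$$
is a random closed subgroup of the centre of $\bar U$. In (\ref{eq:almost}), $x_k$ has the stationary law and $t-k\to\infty$. So for each $j$, with probability at least $c$, the function $\Psi(\cdot,j)$ has a zero with $c\le|s|\le C$. The zero sets are nested and the constants do not depend on $j$. Thus $\mathcal S$ is nontrivial with positive probability.

Since $\Psi_i(x,s,j)=\Psi_{i+1}(x,asa^{-1},j-1)$, the shift takes $\mathcal S$ to $a\mathcal Sa^{-1}$. For any closed subgroup $\mathcal S$ of the centre, $a^i\mathcal Sa^{-i}$ converges as $i\to\infty$ to an $a$-invariant linear subspace: the identity component converges in the Grassmannian, and the other components escape. By Poincar\'e recurrence, $\mathcal S$ is almost surely an $a$-invariant subspace. By ergodicity it is constant, and it is nontrivial. Let $S\subset\mathcal S$ be an eigenline of $\ad H$, with eigenvalue $\lambda$.

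\emph{Step 7: entropy.} Fix an integer $R>0$ and let $t\to\infty$. Let $s$ be uniform in the unit ball of $S$, independent of everything else, and put $\tilde\Xi=a^{R-t}sa^{t-R}\,\Xi_t$. By Step~6, the laws of $\Xi_t$ and $\tilde\Xi$ given $x_0$ are $o(1)$ apart on average. A cell of $\cP_{t-R}$ meets at most $C^R$ cells of $\cP_t$, so the conditional entropy of $\cP_t$ given $\cP_{t-R}$ is uniformly continuous in total variation. Also $\cG_{t-R}$ determines $\cP_{t-R}(\tilde\Xi)$ up to boundedly many choices. Thus, with errors independent of $R$,
$$Re_V+O(1)=\sH(\cP_t(\tilde\Xi)\,|\,\cP_{t-R}(\tilde\Xi),x_0)\ge\sH(\cP_t(\tilde\Xi)\,|\,\cG_{t-R})-O(1).$$
In the last entropy, the cell of $\tilde\Xi$ modulo $S$ contributes $Re_{V'}-o(R)$, by stationarity. It does not depend on $s$. Given everything except $s$, the cell of $\tilde\Xi$ still has entropy $\lambda R-O(1)$. Add the two contributions, divide by $R$, and let $R\to\infty$.
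\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
We have $e_V\ge\min(h_0,h_V)$, by induction on $\dim\bar U$. Indeed, if $V\neq U$ and $e_V<h_0$, then Lemma~\ref{lem:drift} gives $e_{V'}<h_0$. So $e_{V'}=h_{V'}$ and $e_V\ge h_{V'}+\lambda=h_V$.

By ergodic decomposition, $\lim_t\int\iota_t\,d\mu\ge\min(h_0,h_V)$ for every stationary law $\mu$. The chain is Feller by (M2), so the stationary laws form a compact set. As $\iota_t$ is continuous and monotone in $t$, there is one $t$ with $\int\iota_t\,d\mu>\min(h_0,h_V)-\eps'/2$ for all of them. By (\ref{eq:chainrule}),
$$E_n(x)\ge\sum_{k=0}^{n-t}\EE_x\,\iota_t(x_k).$$
Every limit of Ces\`aro averages of the laws of $x_k$, with varying initial states, is stationary. The theorem follows, since $E_n(x)=\sH_x(\cP_n(\pi\xi_n))+O(1)$.
\end{proof}

\textbf{From entropy to dimension.}
We return to the original time scale. The following argument is a form of the method of local entropy averages \cite{HS}. For $\lambda>0$ let $V_\lambda=\exp\bigoplus_{\lambda'>\lambda}\fg_{\lambda'}$. There are finitely many such groups, and $h_{V_\lambda}=\sum_{\lambda_i\le\lambda}\lambda_i$.

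Take $\eps_j\to0$, compact sets $E_j$ whose interiors increase to $X$, and the corresponding chains, with targets successively further out. Group the steps of the $j$th chain into \emph{blocks} of a common duration at least $j$. Make this duration so long that Theorem~\ref{thm:proj} holds for all $V_\lambda$ with an error $\eps_j$ per unit time. Run the first chain from a point $x$ for $n_1$ blocks. Pass to the state space of the second chain by two excursions from Lemma~\ref{lem:exc}, run that chain for $n_2$ blocks, and so on. Each $n_j$ is chosen very large compared with all the data of the first $j+1$ chains and the connecting paths.

The result is a random $\xi\in U$ such that $a_t\xi x\Gamma$ stays a bounded distance from the successive tracks. By (M1), $\xi x\Gamma\in\Dav$. If $\rank_\Q\bG\ge2$, the $j$th connecting path also misses $E_j$, and $\xi x\Gamma\in D$.

Let the $b$th block end at time $t_b$. It is a path, and its element of $U$ projects to a cell of $U/V_\lambda$ as in Theorem~\ref{thm:proj}. Let $I_b(\lambda)$ be minus the logarithm of the probability of this cell, given the history before the block. Its conditional mean is bounded below by Theorem~\ref{thm:proj}, and its variance is bounded in terms of $j$. If the $n_j$ grow fast, the strong law for martingales applies to the partial sums for each of the finitely many $V_\lambda$. Together with (\ref{eq:KY}), it shows that almost surely
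$$\liminf_{s\to\infty}\frac1s\sum_bI_b(s/t_b)\ge m-\kappa.$$
Only the $o(s)$ blocks with $t_b\le s/\lambda_m$ contribute. Fix $\eps>0$, and choose $s_0$ and an event $\mathcal E$ of positive probability on which the sum exceeds $(m-\kappa-\eps)s$ for all $s\ge s_0$.

Let $z\in U$ and $s\ge s_0$. If $d(\xi,z)\le e^{-s}$, then $a_{t_b}\xi z^{-1}a_{-t_b}$ is bounded modulo $V_{s/t_b}$. So the cell of the $b$th block is one of at most $C$ cells determined by $z$ and the earlier history. Call this event $\mathcal A_b$. The conditional expectation of $1_{\mathcal A_b}e^{I_b(s/t_b)}$ is at most $C$. Hence the product of these variables has expectation $e^{o(s)}$, and
$$\PP\big(\mathcal E\cap\{d(\xi,z)\le e^{-s}\}\big)\le e^{-(m-\kappa-\eps)s+o(s)}.$$
The mass distribution principle gives the lower bounds in Theorem~\ref{thm:main}.

\section{Height functions}\label{S:Height}
In this section we construct a proper function on $X$ whose averages over unstable leaves decay at the rate $\delta$ outside a compact set.

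Identify $\fa$ with its dual by the Killing form; then $\omega_\alpha\in\fa_0$. For $I\subset\Delta$ and $p\in\fa_0$, let $p_I$ be the orthogonal projection of $p$ to the span of $\{\omega_\alpha:\alpha\in I\}$.

\begin{lemma}\label{lem:form}
There is $p\in\fa_0$ with $\max_\Pi(\rho-p_I)\le\sigma$ for every nonempty $I\subset\Delta$.
\end{lemma}
\begin{proof}
Write $\rho=\rho'+\rho_0$, where $\rho'$ comes from the roots that vanish on $\fa_0$ and $\rho_0\in\fa_0$. The set
$$\mathcal B=\{\mu\in\fa_0:\textstyle\max_\Pi(\rho'+\mu)\le\sigma\}$$
is convex. It is invariant under the rational Weyl group $W_0$, since each element of $W_0$ is induced by an element of $W$ that fixes $\rho'$. Write $\mu\preceq\mu'$ if $\mu$ lies in the convex hull of $W_0\mu'$. Put $\rho^I=\rho_0-(\rho_0)_I$, which is half the sum of the positive $\Q$-roots spanned by $\Delta\setminus I$. With $p=\rho_0-\mu$, we need $\mu$ such that
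\begin{equation}\label{eq:goal}
\rho^I+\mu_I\in\mathcal B\quad\text{for all }I\ne\emptyset.
\end{equation}
By the definition of $\sigma$ and linear programming duality, $\mathcal B$ meets the line $\rho^\alpha+\R\omega_\alpha$ for each $\alpha$.

We claim that (\ref{eq:goal}) holds for all $I\ni\alpha$ provided that
\begin{enumerate}
\item[(i)] $\rho^\alpha+\mu_\alpha\in\mathcal B$, and
\item[(ii)] $\mu-\mu_\alpha$ lies in the convex hull of the orbit of $\rho^\alpha$ under the Weyl group of $\Delta\setminus\{\alpha\}$.
\end{enumerate}
This hull is the set of sums $\sum c_\beta\beta$ with $|c_\beta|\le\frac12$, over the positive roots spanned by $\Delta\setminus\{\alpha\}$. Average such an expression for $\mu-\mu_\alpha$ over the Weyl group of $\Delta\setminus I$. This gives one for $\mu_I-\mu_\alpha$ that uses no root spanned by $\Delta\setminus I$. So $\rho^I+\mu_I-\mu_\alpha$ lies in the hull, and $\rho^I+\mu_I\preceq\rho^\alpha+\mu_\alpha$, proving the claim.

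Call $\alpha$ \emph{balanced} if $\rho^\alpha\in\mathcal B$. By the claim, $\rho^I\in\mathcal B$ whenever $I$ contains a balanced root. Let $\alpha\mapsto\alpha'$ be the opposition involution. The points $\rho^\alpha+z\omega_\alpha$ and $\rho^{\alpha'}-z\omega_{\alpha'}$ are $W_0$-conjugate, so $\alpha$ is balanced if $\alpha=\alpha'$. Thus $\mu=0$ works unless the rational root system has type $D_{2k+1}$, $A_{d-1}$ or $E_6$. In these types all multiplicities are equal, and we scale them to be $1$. We use Bourbaki's numbering, with fundamental weights $\varpi_i$ and roots of squared length $2$.

\emph{Type $D_{2k+1}$, $k\ge2$.} For either spin root $\alpha$, the dominant conjugate of $\rho^\alpha$ is
$$(k,k,\dots,1,1,0)\preceq(2k-1,2k-2,\dots,1,0,0).$$
The right side is conjugate to $\rho^{\alpha_1}$. So all roots are balanced.

In the other two types we choose $z$ with $\rho^{\alpha_1}+z\varpi_1\in\mathcal B$ and take
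$$\mu=z|\varpi_1|^2(\alpha_1-\alpha_1').$$
Then (i) holds for $\alpha_1$ and $\alpha_1'$, and $\mu_I=0$ if $I$ contains neither. It remains to show that the other roots are balanced, and that (ii) holds for $\alpha_1$ with a suitable $z$; it then holds for $\alpha_1'$ by symmetry.

\emph{Type $A_{d-1}$, $d\ge3$.} The coordinates of $\rho^{\alpha_1}+z\varpi_1$ are $z,\frac{d-2}2,\frac{d-4}2,\dots,-\frac{d-2}2$, each reduced by $z/d$. The sum of the $k$ largest is at least
$$\Big(1-\frac kd\Big)\frac{k(d-1-k)}2+\frac kd\Big(z+\frac{(k-1)(d-k)}2\Big)-\frac{kz}d=\frac{d-2}d\cdot\frac{k(d-k)}2.$$
For $2\le j\le d-2$, the corresponding sum for $\rho^{\alpha_j}$ is $\frac12(k_1l_1+k_2l_2)$, where $k_1+k_2=k$, $k_1+l_1=j$ and $k_2+l_2=d-j$. Put $s=k_1l_2+k_2l_1$. Then $2k_1l_1\le(j-1)s$, $2k_2l_2\le(d-j-1)s$ and $k(d-k)=k_1l_1+k_2l_2+s$. So this sum is no larger than the first, and $\alpha_j$ is balanced.

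For $|z|\ge\frac{d-2}2$, the vector $\rho^{\alpha_1}+z\varpi_1$ increases with $|z|$ in the order $\preceq$. So we may take $|z|\le\frac{d-2}2$. If $d=3$, then $\mu-\mu_{\alpha_1}$ has coordinates $\pm z$ in the remaining block, and (ii) holds. If $d\ge4$, its coordinates are $z$ once, $z/d$ taken $d-4$ times, and $-z(d-2)/d$ twice. The hull in (ii) is symmetric, so assume $z\ge0$. We need the $k$ largest coordinates to have sum at most $k(d-1-k)/2$. This holds for $k=1,d-3,d-2$, and by concavity for the other $k$.

\emph{Type $E_6$.} The roots $\alpha_2$ and $\alpha_4$ are balanced. In the basis $(\varpi_i)$ the dominant conjugates are as follows.
$$\begin{array}{ll@{\qquad}ll}
2\rho^{\alpha_2}&(2,1,1,0,1,2)&\rho^{\alpha_1}&(1,1,0,1,0,1)\\
2\rho^{\alpha_3}&(1,1,1,0,1,1)&\rho^{\alpha_1}+2\varpi_1&(1,0,1,1,0,1)\\
2\rho^{\alpha_5}&(1,1,1,0,1,1)&\rho^{\alpha_1}-2\varpi_1&(1,0,0,1,1,1)
\end{array}$$
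So $\alpha_3$ and $\alpha_5$ are balanced. The vectors $\varpi_3-\varpi_2$ and $\varpi_5-\varpi_2$ are nonnegative combinations of simple roots. Hence $\rho^{\alpha_1}\preceq\rho^{\alpha_1}+z\varpi_1$ for $z=\pm2$, and by convexity of support functions for all $|z|\ge2$. We may therefore take $|z|\le2$. In the standard coordinates of $D_5$,
$$\mu-\mu_{\alpha_1}=-\tfrac{2z}3(3,-1,1,1,1),\qquad\rho^{\alpha_1}=(4,3,2,1,0),$$
and (ii) follows by comparing partial sums of absolute values.
\end{proof}

Fix $p$ as in the lemma. Evaluating at $H$ gives $p_\alpha(H)\ge\delta$, so $p$ is positive on the nonzero points of the dominant cone $\fa_0^+$.

\textbf{Reduction theory.}
Let $v_\alpha$ be a rational vector representing the Lie algebra of the unipotent radical of $P_\alpha$. Let $\mathsf A:G\to\fa$ be the Iwasawa projection, so that $\|gv_\alpha\|=e^{\omega_\alpha(\mathsf A(g))}\|v_\alpha\|$. Choose a $\Gamma$-invariant rational lattice $M_\alpha$ in the span of $Gv_\alpha$, and define $\eta:X\to\fa_0$ by
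$$\omega_\alpha(\eta(g\Gamma))=-\log\min\{\|gw\|:0\ne w\in M_\alpha\}\qquad(\alpha\in\Delta).$$

\begin{lemma}\label{lem:red}
The map $\eta$ is Lipschitz and proper, and its image lies within a bounded distance of $\fa_0^+$. For each $x\in X$ there is $k_x\in K$ such that
$$\omega_\alpha(\eta(gx)-\eta(x))=-\omega_\alpha(\mathsf A(gk_x))\quad\text{whenever}\quad\alpha(\eta(x))\ge C(|g|+1).$$
\end{lemma}
\begin{proof}
The Lipschitz property is clear. By the theorem on Siegel sets \cite[\S15]{Bo}, $x=k_x\exp(-\eta_0)bq\Gamma$. Here $\eta_0\in\fa_0$ is a bounded distance from $\fa_0^+$, $b$ lies in a fixed compact subset of the minimal rational parabolic subgroup, and $q$ lies in a fixed finite subset of $\bG(\Q)$. Every $\fa_0$-weight in the span of $Gv_\alpha$, apart from that of the line $\R v_\alpha$, is $\omega_\alpha-\alpha$ minus a sum of simple roots. So the shortest vector of $\exp(-\eta_0)bqM_\alpha$ on this line has length comparable to $e^{-\omega_\alpha(\eta_0)}$. Every vector off the line is longer by a factor at least $ce^{\alpha(\eta_0)}$. Thus $\eta(x)=\eta_0+O(1)$. Under the stated condition the same lattice vector is shortest for $x$ and $gx$, which gives the formula.
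\end{proof}

\begin{theorem}\label{thm:height}
For each $\tau\ge1$ there are a function $f\ge1$ on $X$ and a compact set $E_\tau$ such that, for $u$ uniform in the unit ball of $U$,
$$\EE f(a_\tau ux)\le C\tau^Ce^{-\delta\tau}f(x)\qquad(x\notin E_\tau).$$
Moreover $\log f$ is $C$-Lipschitz and $\log f\ge c|\eta|-C\tau$. The constants do not depend on $\tau$.
\end{theorem}
\begin{proof}
Let $\pr:\fa_0\to\fa_0^+$ be the nearest point projection. The space $\fa_0$ is covered by the cones $\mathcal R_I$, $I\subset\Delta$, generated by the $\omega_\alpha$ with $\alpha\in I$ and the $-\beta$ with $\beta\in\Delta\setminus I$. On $\mathcal R_I$ we have $p\circ\pr=p_I$, and $\alpha\ge0$ for all $\alpha\in I$. Define $\eta_\tau$ by $\alpha(\eta_\tau)=C_2\tau$ for all $\alpha\in\Delta$, with $C_2$ large, and put
$$f(x)=\exp p\big(\pr(\eta(x)-\eta_\tau)\big).$$
The statements about $\log f$ follow from Lemma~\ref{lem:red} and the positivity of $p$.

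The segment from $\eta(x)-\eta_\tau$ to $\eta(a_\tau ux)-\eta_\tau$ has length $O(\tau)$. For $x$ outside a compact set $E_\tau$ it misses $\mathcal R_\emptyset$. If it meets $\mathcal R_I$, then Lemma~\ref{lem:red} applies to every $\alpha\in I$. The increment of $p\circ\pr$ along the segment is a convex combination of the increments of these $p_I$. Hence
$$f(a_\tau ux)\le f(x)\sum_{I\ne\emptyset}e^{-p_I(\mathsf A(a_\tau uk_x))}.$$
Write $u\in Q^-k$ with $k\in K$. The $Q^-$-factor stays bounded under conjugation by $a_\tau$, and $k$ has bounded density on $(K\cap Z)\backslash K$. So the mean of the $I$th term is at most $C\int_Ke^{-p_I(\mathsf A(a_\tau k))}dk$. By Kostant's convexity theorem $\mathsf A(a_\tau k)\in\tau\Pi$. Lemma~\ref{lem:form} and Harish-Chandra's estimate \cite[Prop.~7.15]{Kn} then bound this integral by
$$e^{\sigma\tau}\int_Ke^{-\rho(\mathsf A(a_\tau k))}dk\le C\tau^Ce^{(\sigma-\rho(H))\tau}=C\tau^Ce^{-\delta\tau}.\qedhere$$
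\end{proof}

\section{Upper bound calculation}\label{S:Upper}
In this section we finish the proof of Theorem~\ref{thm:main} by showing that $\Pdim\Dav\le\dim G-\kappa$.

Fix $x_0\in X$ and $\eps>0$, and take $\tau$ so large that $C\tau^C\le e^{\eps\tau}$ in Theorem~\ref{thm:height}. Let $B$ now be the unit ball of $U$, and put $B_t=a_{-t}Ba_t$. Let $u_1,u_2,\dots$ be independent and uniform in $B$, and set $x_k=a_\tau u_kx_{k-1}=a_{k\tau}\xi_kx_0$. A step from outside $E_\tau$ multiplies the conditional mean of $f$ by at most $e^{-(\delta-\eps)\tau}$, and any step multiplies $f$ by at most $e^{C\tau}$. Let $\mathcal A_n$ be the event that $x_k\in E_\tau$ for at most $\eps n$ values $k<n$. It follows that, with $t=n\tau$,
\begin{equation}\label{eq:moment}
\EE\big(f(x_n)1_{\mathcal A_n}\big)\le f(x_0)e^{-(\delta-C\eps)t}.
\end{equation}

Let $E'$ be a large compact neighbourhood of $E_\tau$. Let $A_n$ be the set of $u\in U$ with $|u|\le\frac14$ such that $a_{k\tau}ux_0\in E'$ for at most $\eps n$ values $k<n$. If $\xi_n\in B_tA_n$, then $\mathcal A_n$ occurs. For large $\tau$, the element $\xi_n$ is $u_1$ multiplied on the left by a small independent element, so it has constant density $1/\mathrm{vol}(B)$ on the ball of radius $\frac12$. Since $f\ge1$, (\ref{eq:moment}) shows that $B_tA_n$ has volume $O(e^{-(\delta-C\eps)t})$. The volume of $B_t$ is $ce^{-ht}$. So $A_n$ is covered by $O(e^{(h-\delta+C\eps)t})$ right translates of $B_t^2$.

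Each of these translates is covered by $O(\prod_ie^{(\lambda_*-\lambda_i)^+t})$ balls of radius $e^{-\lambda_*t}$. By (\ref{eq:KY}), every set $\bigcap_{n\ge n_0}A_n$ therefore has upper box dimension at most $m-\kappa+C\eps$. These countably many sets cover $\{u:|u|\le\frac14,\ ux_0\in\Dav\}$. Letting $\eps\to0$ proves the upper bound, and with it Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:deg}]
For a nonzero rational vector $v$, the set $D_v=\{g:a_tgv\to0\}$ is a real algebraic subset of $G$, and on it the convergence has a fixed exponential rate. The proof of Lemma~\ref{lem:red} shows that $\|gv\|\ge ce^{-C|\eta(g\Gamma)|}$. So for $g\in D_v$ we have $f(a_tg\Gamma)\ge e^{c't}$ for all large $t$, with $c'>0$ independent of $\tau$. Adding this condition to the definition of $A_n$ and using (\ref{eq:moment}) replaces $\delta$ by $\delta+c'$ in the argument above. Hence $\dim D_v<\dim G-\kappa$. There are countably many sets $D_v$ and their dimensions are integers, so their union also has dimension less than $\dim G-\kappa$.
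\end{proof}

\end{document}
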